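# Short Universal Cut Graphs and Pants Decompositions of Triangulated Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can all surfaces of genus $g$ be cut open cheaply along one and the same pattern? On a surface with $n$ triangles, the canonical system of loops has length $O(gn)$, which is quadratic in $n$ in the worst case, while the known lower bound for arbitrary patterns is $n^{7/6-\varepsilon}$. We prove that the correct exponent is $4/3$.

More precisely, an explicit combinatorial map of a cut graph can be embedded with length $O(g^{1/3+\varepsilon}n)$ on every triangulated orientable surface of genus $g$. Conversely, every combinatorial map needs length $\Omega(g^{1/3}n/\log^3 g)$ on almost all one-vertex triangulations.

The upper bound also applies to pants decompositions. In particular, every closed hyperbolic surface has a pants decomposition of total length $O(g^{4/3+\varepsilon})$. The best exponent known was $3/2$, which is also the one that Buser's square root conjecture would give.

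## 1 Introduction

To compare two surfaces of the same genus, one can cut each of them into a polygon and identify the two polygons. This requires the two cut graphs to have the same *combinatorial map*. One would therefore like to have, in each genus, a single map with a short embedding on every surface. In this article we determine how short such a universal cut graph can be. Our construction also improves the known bounds for pants decompositions and canonical homology bases.

All surfaces are orientable. We write $g$ for the genus and $n$ for the number of triangles. Throughout, $\varepsilon>0$ is arbitrary, and implied constants may depend on it.

**Cut graphs with a prescribed combinatorial map.** The classical choice is the canonical system of loops. It can be embedded with length $O(gn)$, and this is optimal for that map [14, 18]. Colin de Verdière, Hubard, and de Mesmay [10] raised the question of whether other maps do better. They proved that, for infinitely many pairs $(g,n)$, every map needs length $n^{7/6-\varepsilon}$ on most surfaces. To our knowledge, no map was known to beat $O(gn)$.

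Let $M_g$ be the map consisting of a path with $g$ vertices and two interlaced loops at each vertex, all attached on the same side of the path. We prove that $M_g$ can always be embedded with length $O(g^{1/3+\varepsilon}n)=O(n^{4/3+\varepsilon})$ (Corollary 3.2). We also prove that, in every large genus, every map needs length $\Omega(n^{4/3}/\log^3 n)$ on almost all triangulations with $n=4g-2$ (Theorem 6.1).

**Pants decompositions and homology bases.** Every closed hyperbolic surface has a pants decomposition whose curves have length $O(g)$ [6]. Buser conjectured that $O(\sqrt g)$ is possible, which would give total length $O(g^{3/2})$. Parlier [17] recently obtained total length $O((g\log g)^{3/2})$ unconditionally and asked for the correct exponent. It is at least $7/6$, by a theorem of Guth, Parlier, and Young [12].

We show that it is at most $4/3$ (Corollary 3.3). On triangulations, we obtain pants decompositions of length $O(g^{1/3+\varepsilon}n)$, which improves the bound $O(g^{3/2}n^{1/2})$ of [10] when the genus is large. On hyperbolic surfaces with systole bounded below, we obtain canonical homology bases of total length $O(g^{4/3+\varepsilon})$, where Buser and Seppälä [7] give $O(g^2)$. All these results are existence statements; we do not provide an efficient algorithm.

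**Techniques.** The upper bounds follow from one theorem on canonical homology bases (Theorem 3.1). Its core is that a *random* surface can be split into $D$ pieces of equal genus while its length is multiplied by only about $D^{1/3}$ (Section 4). We plant such a splitting, and prove with an entropy inequality that planting hardly changes the distribution of the surface (Section 5). The pieces are again random, so the process can be iterated. An arbitrary surface either has a sparse cut, or is an expander. In the second case we cut most of it into a few layers, each of which is random (Section 3).

Several ingredients come from earlier work. Transfer from planted to uniform models is a standard tool for random constraint satisfaction problems [1]. The entropy functional of Section 5 is the one behind Bowen's $f$-invariant [5] and the star–edge inequality [2]. The duality between entropy inequalities and multilinear inequalities is explained in [8]. Layers built around the contour of a spanning tree appear in [17]. The lower bound follows the counting strategy of [10, 12]; see [4] for a related count of pants decompositions.

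## 2 Preliminaries

### 2.1 Surfaces and Ribbon Graphs

We follow the conventions of [10]. A triangulation $G$ may have loops and multiple edges. The **length** of a curve or graph on a triangulated surface is its number of crossings with the dual graph $G^*$. A **cut graph** is an embedded graph whose complement is a disk.

A **ribbon graph** $Y$ is a graph with a cyclic order of the half-edges at each vertex. We identify it with an oriented surface with boundary, made of a disk for each vertex and a band for each edge. Its **faces** are its boundary components, and $g(Y)$ is the sum of the genera of its components. If $Y$ has $c$ components and $f$ faces, then $2g(Y)=2c-\chi(Y)-f$. Deleting an edge lowers the genus by zero or one.

We call $Y$ **reduced** if each component has one face. To **reduce** $Y$, we repeatedly delete an edge incident to two distinct faces. This preserves the genus and deletes fewer than $f$ edges.

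A **drawing** of a ribbon graph $Z$ in $Y$ is an orientation-preserving embedding in which the vertices of $Z$ lie in disks and the edges of $Z$ run through bands lengthwise. We write $\operatorname{mult}_e(Z)$ for the number of times they run through the band of $e$. The **multiplicity** of the drawing is $\max_e\operatorname{mult}_e(Z)$. We use the same terms for families of curves. Drawings can be composed.

### 2.2 Canonical Bases

A **canonical basis** of $Y$ is a family of simple closed curves $a_1,b_1,\dots,a_{g(Y)},b_{g(Y)}$ in which $a_i$ crosses $b_i$ once and there are no other intersections. Let $\mu(Y)$ be the least multiplicity of a canonical basis, and let
$$w(x)=\max\{\mu(Y): g(Y)\le x\}.$$

In every connected ribbon graph of genus $g\ge1$ one can draw, with multiplicity one, a trivalent ribbon graph of genus $g$ with one face. To obtain it, reduce, remove the vertices of degree one and two, and expand the other vertices into trivalent trees. The result has $4g-2$ vertices. It therefore suffices to bound $\mu$ on these graphs, and $w$ is finite.

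**Lemma 2.1.** *If a reduced ribbon graph $Z$ with components $Z_i$ is drawn in $Y$ with multiplicity at most $s$, then*
$$\mu(Y)\le \max_e\sum_i \operatorname{mult}_e(Z_i)\,\mu(Z_i)+(s+1)\,w\big(g(Y)-g(Z)\big).$$

*Proof.* Each $Z_i$ has one boundary component, so the complement $Y'$ of $Z$ in $Y$ has genus $g(Y)-g(Z)$. The arc across the middle of a band of $Y$ meets $Y'$ in at most $s+1$ subarcs. Add further disjoint arcs until $Y'$ is cut into disks. This presents $Y'$ as a ribbon graph with one band for each arc. Now take the union of optimal canonical bases of $Y'$ and of the $Z_i$. ∎

### 2.3 Tools from Probability and Graph Theory

We write $H$ for entropy and $I$ for mutual information, and use their basic properties, including Pinsker's inequality. On a fixed finite set, two laws at total variation distance $\tau$ have entropies differing by $O(\sqrt\tau)$. The norm $\|\cdot\|$ is the $L^2$ norm on a probability space.

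**Theorem 2.2** (Finner [11]). *Let $f_1,f_2,f_3$ be functions of a family of independent random variables, each variable being used by at most two of the functions. Then $\mathbb E|f_1f_2f_3|\le\|f_1\|\|f_2\|\|f_3\|$.*

**Theorem 2.3** (Marton [15]). *Let $\pi$ be a random element of a product $\Omega$ of $m$ finite sets, with $H(\pi)\ge\log|\Omega|-h$. Then $\pi$ can be coupled with a uniform element of $\Omega$ so that they differ in at most $\sqrt{mh/2}$ coordinates on average.*

A permutation can be written uniquely as $(1\,j_1)(2\,j_2)\cdots$ with $j_i\le i$, and changing one $j_i$ changes at most three of its values. So Theorem 2.3 also holds, with an extra factor of three, for tuples of bijections of total size $m$.

A graph is a **$\varphi$-expander** if every set $U$ of at most half of the vertices is joined to its complement by at least $\varphi|U|$ edges.

**Theorem 2.4** (Chuzhoy and Nimavat [9, Theorem 1.1]; Krivelevich and Nenadov [13, Theorem 8.1]). *For every $\varphi>0$ there is $c>0$ such that every $n$-vertex $\varphi$-expander of maximum degree three contains, as a minor, every simple graph with at most $cn/\log n$ vertices and edges.*

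Finally, for $k$ a power of two, the **Beneš network** [3] has $k$ input wires, $k$ output wires, and $O(k\log k)$ switches with four wires each. Every bijection from inputs to outputs is realized in it by wire-disjoint paths.

## 3 Short Canonical Bases

Our main result is the following.

**Theorem 3.1.** *Every ribbon graph of genus $g$ has a canonical basis of multiplicity $O(g^{1/3+\varepsilon})$.*

We first derive its consequences, and then reduce it to a statement about random ribbon graphs.

### 3.1 Cut Graphs and Pants Decompositions

**Corollary 3.2.** *The map $M_g$ can be drawn with multiplicity $O(g^{1/3+\varepsilon})$ in every connected ribbon graph of genus $g\geq1$. In particular, it has an embedding of length $O(g^{1/3+\varepsilon}n)$ on every closed surface of genus $g$ with $n$ triangles.*

*Proof.* Cut along an optimal canonical basis. The surface remains connected, and the arc across each band is divided into at most $w(g)+1$ subarcs. Choose a corner at each point $a_i\cap b_i$, and a tree whose leaves are these corners and which crosses each subarc at most once. The contour of the tree gives a simple path through the $g$ corners, with all the loops on the same side. ∎

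**Corollary 3.3.** *Let $g\ge2$.*

1. *Every closed surface of genus $g$ with $n$ triangles has a pants decomposition of length $O(g^{1/3+\varepsilon}n)$.*
2. *Every closed hyperbolic surface of genus $g$ has a pants decomposition of total length $O(g^{4/3+\varepsilon})$.*
3. *If moreover its systole is at least a fixed positive constant, it has a canonical homology basis of total length $O(g^{4/3+\varepsilon})$.*

*Proof.* A surface of genus zero with $b\geq3$ boundary components has a pants decomposition of multiplicity $O(\log b)$, by the proof of [10, Proposition B.2]. For (1), apply this after cutting along $a_1,\dots,a_g$.

A closed hyperbolic surface contains a graph $Y$ with $O(g)$ edges of bounded length whose complement consists of disks and annuli [17, Section 2]. Take the boundary curves of the ribbon graph $Y$, the curves $a_i$ of an optimal canonical basis of $Y$, and pants decompositions of the resulting pieces of genus zero. These curves have total length $O(g\,w(g)\log g)$ and cut the surface into disks, annuli, and pairs of pants. Discarding contractible curves and duplicates proves (2).

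For (3), apply Theorem 3.1 to the Delaunay triangulation of a net of small constant mesh, which has total length $O(g)$. ∎

### 3.2 From Random to Arbitrary Ribbon Graphs

From now until the end of Section 5, fix $\alpha\in(1/3,1/2)$. If $Z$ is drawn in $Y$ and has components $Z_i$, its **load** on an edge $e$ is $\sum_i\operatorname{mult}_e(Z_i)\,g(Z_i)^\alpha$. Deleting edges of $Z$ does not increase the load.

A **forest model** is a ribbon forest with dangling half-edges, called **legs**, in which every vertex has degree at most three, legs included. Each leg has a **type**. Types come in pairs $t\ne\bar t$, and the numbers $n_t$ and $n_{\bar t}$ of legs of these two types are equal. For each pair, we join the legs of type $t$ to those of type $\bar t$ by an independent uniformly random bijection. This yields a random ribbon graph. The new edges are its **chords**, and the edges of the forest are its **fixed edges**.

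The next proposition says that almost all the genus of such a graph is carried by pieces of small load.

**Proposition 3.4.** *There are constants $\theta<1$ and $A$, depending only on $\alpha$, with the following property. Let $Y$ be given by a forest model with at most $2n$ legs and at most $R$ types, where $n\ge2$, and let $j\ge0$ be an integer. For each outcome of $Y$ one can draw in $Y$ a ribbon graph $Z$, with multiplicity at most $A^{j+1}$ and load at most $2\theta^jn^\alpha$ on every edge, so that*
$$\mathbb E[2g(Z)]\ge-\chi(Y)-A^{j+2}Rn^{19/20}.$$

It is proved in Sections 4 and 5.

*Proof of Theorem 3.1.* Let $s_0$ be the absolute constant that bounds the multiplicity in the last step below. Choose $\eta\in(0,1/2)$, and then $\varphi>0$, such that
$$(s_0+1)(40\eta)^\alpha\le\tfrac12,\qquad (1-\eta/2)^\alpha+2(4\varphi)^\alpha\le1 .$$
We prove $w(g)\le Kg^\alpha$ by induction on $g$. The inductive step works for $g\ge g_0$, where $g_0$ and all asymptotic estimates are independent of $K$. We choose $K$ to cover the cases $g<g_0$. So let $Y$ be trivalent, with one face and $n=4g-2$ vertices.

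**Sparse cuts.** Start with $G'=Y$. While $G'$ has at least $(1-\eta)n$ vertices and is not a $\varphi$-expander, remove from it a set of vertices violating the expansion condition.

Suppose that fewer than $(1-\eta)n$ vertices remain. Then deleting at most $\varphi n$ edges splits $Y$ into components with at most $(1-\eta)n$ vertices, hence of genus at most $(1-\eta/2)g$. After reducing them, Lemma 2.1 gives
$$\mu(Y)\le w\big((1-\eta/2)g\big)+2w(4\varphi g)\le Kg^\alpha .$$
We may therefore assume that $G'$ is a $\varphi$-expander with at least $(1-\eta)n$ vertices.

**A router.** By expansion, there is an integer $r=O(\log\log n)$, $r\ge3$, such that any two sets of at least $n/\log^4n$ vertices of $G'$ are at distance at most $r$. Let $\ell=\lceil3^r\log n\rceil$, and let $k$ be a power of two with $k\ell=\Theta(n/\log^3n)$.

A *router* is obtained from the Beneš network as follows. Replace each switch by a copy of $K_{3,3}$ with four subdivided edges, attaching the wires to the subdivision vertices. Then attach the $k$ outputs to the vertices of a path, the *hub*.

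Take $\ell$ routers and $k$ paths $P_1,\dots,P_k$ with $\ell$ vertices each, and attach the $i$th input of the $j$th router to the $j$th vertex of $P_i$. This graph has maximum degree three and size $O(n/\log^2n)$. By Theorem 2.4, $G'$ contains a subdivision of it.

In this subdivision, keep one router with at most $n/\ell$ vertices, and keep the paths $P_i$ with at most $2n/k$ vertices. At least $k/2$ paths are kept. Extend this connected subgraph to a spanning one, by joining every other vertex of $Y$ to a neighbor that is closer to the subgraph. For each kept path, let $T_i$ be the tree formed by $P_i$ and its descendants of depth at most $r$. The trees $T_i$ are disjoint, and each has at most $\tau=2\cdot3^rn/k=(\log n)^{O(1)}$ vertices.

All but $o(n)$ vertices of $G'$ are within distance $r$ of a kept path, and only $3^rn/\ell=o(n)$ vertices are within distance $r$ of the router. So the trees $T_i$ cover all but $2\eta n$ vertices.

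Finally, add edges of $Y$ joining distinct faces of the spanning subgraph until it has one face; this is possible because $Y$ has one face. Call the result $Y_0$. Its cycle rank is $O(k\log k)=o(g)$, and it has the following property.

> $(*)$ Choose at most one point of $\partial Y_0$ on the disks of each $T_i$, and let $\sigma$ be a permutation of these points. Then $Y_0$ contains a forest, with multiplicity bounded by an absolute constant, whose contours lead from each chosen point $x$ to $\sigma(x)$ and which meets $\partial Y_0$ only at these points.

Indeed, give each cycle of $\sigma$ its own subpath of the hub, with one output for each of its points. Assign the points to these outputs according to their cyclic order around the subpath. Join each point to its output through $T_i$ and the network. At most two paths enter each switch. The switch is non-planar, so its ribbon surface has positive genus. The first path can therefore be made non-separating in it, and the second disjoint from the first. Up to subdivision there are finitely many configurations of a switch, so the multiplicity is bounded.

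**Layers.** We call the $2g-o(g)$ edges outside $Y_0$ *links*. Their ends lie on the oriented circle $\Gamma_0=\partial Y_0$. Just before each end, on the same disk, place a point called a *slot*. A slot is *good* if its vertex belongs to some $T_i$. At most $4\eta n$ slots are not good. Let $q=\lceil\tau\log^2n\rceil$.

We construct disjoint sets of links $S_1,S_2,\dots$, and let $\Gamma_i$ be the boundary of $Y_0\cup S_1\cup\dots\cup S_i$. Every slot lies on $\Gamma_i$, and we maintain that each circle of $\Gamma_i$ has at least $q$ slots.

The *window* of an end of an unused link consists of the $q$ slots following it on $\Gamma_i$. An unused link is *eligible* if its two windows are disjoint and each has at least $q/2$ good slots. If at least $\eta n$ links are eligible, we greedily choose a set $S_{i+1}$ of at least $\eta n/(4q+1)$ of them with pairwise disjoint windows. Each arc of $\Gamma_i$ between consecutive ends of $S_{i+1}$ then contains a whole window, so the invariant persists. Otherwise we stop. This happens after $\lambda=(\log n)^{O(1)}$ rounds. Let $S=S_1\cup\dots\cup S_\lambda$, and let $U$ be the set of unused links.

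In each $T_i$ that has slots, pick one of them independently and uniformly at random, and call it a *junction*. A window with $q/2$ good slots contains no junction with probability at most $e^{-q/(4\tau)}=o(1/n)$. So we can fix the junctions in such a way that the windows of all the chosen links contain one. Then, for every $i$, each circle of $\Gamma_i$ contains a junction, and each arc of $\Gamma_i$ between consecutive junctions contains at most one end of $S_{i+1}$.

**Making the layers random.** Let $\sigma$ be a uniformly random permutation of the junctions. Define $\Gamma_i^\sigma$ by cutting $\Gamma_i$ at the junctions, and continuing the arc that arrives at $x$ with the arc that leaves $\sigma(x)$.

For a family of circles $\Gamma$, write $\Gamma+S'$ for the ribbon graph obtained by attaching the links of $S'$, all on the same side. By $(*)$, the ribbon graph $Z^\sigma=\Gamma_0^\sigma+S$ can be drawn in $Y_0\cup S$ with bounded multiplicity: its circles follow $\partial Y_0$ and the contours of the forest.

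Reconnecting at junctions commutes with surgery along links. Hence $\Gamma_i^\sigma$ is the outer boundary of the layer $Y_i^\sigma=\Gamma_{i-1}^\sigma+S_i$. Drawing each layer just outside the previous one, we draw all the layers disjointly in $Z^\sigma$, each with multiplicity at most two.

Cutting $Y_i^\sigma$ at the junctions leaves a forest that does not depend on $\sigma$. So $Y_i^\sigma$ is given by a forest model with two types, "arriving" and "leaving", and $-\chi(Y_i^\sigma)=|S_i|$. Apply Proposition 3.4 to each layer, with $j=\lfloor\sqrt{\log n}\rfloor$. We obtain a ribbon graph $Z'$ drawn in $Z^\sigma$, with multiplicity $n^{o(1)}$, with load at most $4\lambda\theta^jn^\alpha=o(g^\alpha)$, and with
$$\mathbb E\big[|S|-2g(Z')\big]\le n^{0.95+o(1)} .$$

The quantity in brackets is non-negative, since each component of $Z^\sigma$ has at least two faces and so $2g(Z^\sigma)\le|S|$. The faces of $Z^\sigma$ are the circles of $\Gamma_0^\sigma$ and of $\Gamma_\lambda^\sigma$. Each of these two families corresponds to the cycles of a uniform permutation, so there are $O(\log n)$ faces on average. Fix $\sigma$ such that $|S|-2g(Z')$ and the number of faces of $Z^\sigma$ are both at most $n^{0.96}$.

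Reduce $Z^\sigma$ to a ribbon graph $Z_1$. Delete the edges of $Z'$ that run through a deleted edge, and reduce what remains. This gives a reduced ribbon graph $Z''$ drawn in $Z_1$, with $2g(Z'')\ge|S|-n^{0.97}$. By the bound on the load, its components have genus less than $g$. Lemma 2.1 and the induction hypothesis give
$$\mu(Z_1)\le K\cdot o(g^\alpha)+n^{o(1)}Kn^{0.97\alpha}=K\cdot o(g^\alpha),\qquad 2g(Z_1)\ge|S|-o(g).$$

**The unused links.** The ribbon graph $\Gamma_\lambda+U$ is drawn in $Y$ with multiplicity at most two, disjointly from $Z_1$. It has at most $4g/q+1$ faces, so its genus is at least $|U|/2-o(g)$.

Each slot lies in at most $q$ windows, so at most $8\eta n$ windows have fewer than $q/2$ good slots. Hence all but $9\eta n$ links of $U$ have overlapping windows; delete the exceptions. Next, cut every circle with more than $2q^2$ slots into arcs with between $q^2$ and $2q^2$ slots, and delete the links joining different arcs. This removes $O(g/q)=o(g)$ further edges. After reducing, we have a ribbon graph $Z_2$ with $g(Z_2)\ge|U|/2-9\eta n-o(g)$, whose components have genus at most $q^2$. In particular, $\mu(Z_2)\le K\cdot o(g^\alpha)$.

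**Conclusion.** The reduced ribbon graph $Z_1\sqcup Z_2$ is drawn in $Y$ with multiplicity at most an absolute constant $s_0$, and its genus is at least $g-40\eta g$. By Lemma 2.1,
$$\mu(Y)\le s_0K\cdot o(g^\alpha)+(s_0+1)K(40\eta g)^\alpha\le Kg^\alpha. \qquad∎$$

## 4 Splitting Random Ribbon Graphs

In this section we prove Proposition 3.4, except for one probabilistic statement (Proposition 4.2). We draw about $L$ parallel strands along each edge and give each strand one of $D$ colors. Each color will form one piece. The freedom in choosing where the strands branch provides entropy about $\frac32\log L$ per vertex, whereas making the colors consistent costs $\frac12\log D$. This is why $D$ can be almost $L^3$.

### 4.1 Combs

A **comb** is a forest model in which each tree is an oriented path, each vertex carries exactly one leg, and all the legs are on the left. Its vertices are called **sites**, and $|Y|$ denotes its number of chords. We also allow mixtures, that is, random ribbon graphs that are given by a comb conditionally on some additional information. In a drawing of a comb, its **weight** on an edge counts passages of fixed edges once and passages of chords twice.

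If we reveal the partner of a leg in a forest model, the remaining legs are still matched uniformly. We use this repeatedly.

**Lemma 4.1.** *Let $Y$ be given by a forest model with $b$ trees, $v$ vertices of degree three, at most $2n$ legs, and at most $R$ types.*

1. *The expected number of faces of $Y$ is at most $b+O(R\log n)$.*
2. *One can draw in $Y$, with weight at most two, a mixture $Z$ of combs with at most $2\sqrt n$ paths and $R$ types, such that $|Z|\le\min(n,\,v/2+2\sqrt n)$ and $\mathbb E|Z|\ge-\chi(Y)-O(R\sqrt n\log n)$.*

*Proof.* In both parts we reveal chords one at a time. Let $\rho$ be the number of possible partners at a given step. Each value of $\rho$ occurs at most once for each pair of types, so the sum of $1/\rho$ over all steps is $O(R\log n)$.

(1) Count the boundary components that carry at most one unmatched leg. Initially there are at most $b$, and at the end they are the faces. A chord joining two different boundary components does not increase the count. A chord with both ends on one component increases it by at most two, and only if at most one unmatched leg lies between its ends on one side. This has probability at most $4/\rho$.

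(2) While some tree has between $1$ and $\sqrt n$ legs, reveal the partner of one of them. If it lies in another tree, add the chord to the forest. Otherwise, which has probability at most $\sqrt n/\rho$, delete the chord. Only deletions change $\chi$, and their expected number is $O(R\sqrt n\log n)$.

At the end, the number of unrevealed chords is at least the current value of $-\chi$. Discard the trees without legs. At most $2\sqrt n$ trees remain, and together they have at most $v+4\sqrt n$ legs. Replace each tree by a path following its contour. ∎

### 4.2 The Planted Model

Fix $p\in(0,1)$ with $2^{-\alpha}+p^\alpha<1$, and fix $\beta\in(1/\alpha,3)$. Note that $\beta>2$. For a large integer $L$, put
$$N=L\lceil\log^2L\rceil,\qquad D=\lfloor L^\beta\rfloor,\qquad \theta=2^{-\alpha}+p^\alpha+2(4N+1)D^{-\alpha}.$$
We fix $L$ large enough that $\theta<1$ and that Lemma 5.1 below holds. Implied constants may depend on $L$, except in Section 5.2.

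Our letters are the **colors** $1,\dots,D$ and two special letters $\bot$ and $\top$. The reverse of a word $W$ is denoted by $\overline W$. We define a random triple of words $V=(X^-,X^0,X^+)$, which is active or idle with probability $1/2$ each.

- **Active.** Choose three independent lengths in $\{0,\dots,2N\}$, where the probability of $i$ is proportional to $e^{-|i-N|/L}$. Choose words $W_1,W_2,W_3$ of these lengths and a letter $z$, uniformly subject to all their letters being distinct colors. Toss two independent coins $\xi^-,\xi^+\in\{0,1\}$, each equal to $0$ with probability $p$. Put $X^-=W_1zW_2$ if $\xi^-=1$, and let $X^-$ be empty otherwise. Put $X^+=W_1zW_3$ if $\xi^+=1$, and let $X^+$ be empty otherwise. Finally,
$$X^0=\overline{W_2}\,z\,W_3\ \text{ if }\xi^-=\xi^+=1,\qquad X^0=\overline{X^-}\,\bot\,X^+\ \text{ otherwise.}$$
- **Idle.** The word $X^-=X^+$ has the law of $X^-$ in an active triple, and $X^0=\top$.

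The words $X^-$ and $X^+$ have the same law, and the law of $X^0$ is invariant under reversal.

Consider a comb with $b$ paths, at most $n$ chords, and at most $R$ types. Divide its paths into $b_1\le b+2\sqrt n$ **segments** of at most $\lceil\sqrt n\rceil$ sites. Independently on each segment, generate a Markov chain of triples $V_x$, each distributed as $V$, such that $X_x^+=X_{x'}^-$ whenever the site $x'$ follows $x$. Let $\Xi=(V_x)_x$.

Let $n_{t,y}$ be the number of sites of type $t$ with $X_x^0=y$. Whenever $n_{t,y}>n_{\bar t,\bar y}$, we **mark** the first $n_{t,y}-n_{\bar t,\bar y}$ of these sites. The two counts have the same mean, and their variance is $O(n^{3/2})$ because the segments are independent. So $O(Rn^{3/4})$ sites are marked on average.

The **label** of a site is a new symbol $\dagger=\bar\dagger$ if the site is marked, and $X_x^0$ otherwise. There are now as many sites with type and label $(t,y)$ as with $(\bar t,\bar y)$. Given $\Xi$, the **planted matching** joins these two sets by an independent uniform bijection, for each such pair.

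**Proposition 4.2.** *The planted matching can be coupled with the uniform matching of the comb so that they differ in $O(Rn^{19/20})$ chords on average.*

The proof is given in Section 5.

### 4.3 Proof of Proposition 3.4

Let $B=8N+5$. For an outcome $Y$ of a comb and a real number $m$, let $\gamma_j(Y,m)$ be the largest genus of a ribbon graph that can be drawn in $Y$ with multiplicity at most $B^j$, load at most $\theta^jm^\alpha$ on fixed edges, and load at most $2\theta^jm^\alpha$ on chords. We claim that there is a constant $A_0$ such that, for every comb with $b$ paths, at most $R$ types, and $|Y|\le m\le n$,
$$\mathbb E[2\gamma_j(Y,m)]\ge|Y|-A_0^{j+1}E,\qquad\text{where }E=b+Rn^{19/20}.\tag{1}$$
Together with Lemma 4.1(2), this implies the proposition.

For $j=0$, draw $Y$ in itself and use Lemma 4.1(1). Now assume (1) for $j$. If two outcomes differ in $h$ chords, their values of $\gamma_{j+1}$ differ by at most $hB^{j+1}$, because we can delete the edges running through these chords. By Proposition 4.2, we may therefore use the planted matching, at a cost of $O(B^{j+1}E)$.

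**Drawing the strands.** Along each fixed edge inside a segment, carrying the word $X$, draw parallel strands spelling $\bot X\top$ from the right side to the left side. In the leg of a site, draw strands spelling $\top X^0\top$ if the site is active, and a single strand $\top$ if it is idle. We read the strands of a leg in the direction of the path.

At every site, the incoming word, the outgoing word, and the word of the leg have the form
$$U_1\,c\,U_2,\qquad U_1\,c\,U_3,\qquad \overline{U_2}\,c\,U_3 .$$
Here the letter $c$, the *center* of the site, is $\top$ if the site is idle, $z$ if it is active with $\xi^-=\xi^+=1$, and $\bot$ otherwise. So we can join the strands inside the disk without crossings, using one trivalent vertex for $c$ and parallel arcs for $U_1,U_2,U_3$.

The two ends of an unmarked chord carry reversed words, so their strands fit together. In marked legs and at the ends of segments, the strands stop at vertices of degree one. The strands with letter $c$ form a ribbon graph $Z_c$, and these graphs are disjoint. They have one trivalent vertex per site in total, so
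$$\sum_c\mathbb E[-\chi(Z_c)]\ge|Y|-O(E).$$

**Each piece is random.** Given $\Xi$, the planted matching is that of a comb whose $O(R)$ types are the pairs (type, label). We turn each $Z_c$ into a mixture of combs $Z_c'$. We always discard paths without legs and suppress vertices without legs.

- For a color $c$, the letters at each site are distinct. So the part of $Z_c$ over the segments is a forest, with exactly one leg at each unmarked site whose label contains $c$. Given $\Xi$, this is a forest model. We apply Lemma 4.1(2) to it.
- The graph $Z_\bot$ consists of the segments, with a leg at each unmarked site whose label contains $\bot$. Given $\Xi$, it is a comb.
- For $Z_\top$, condition also on all the chords whose label is not $\top$. The strands $\top$ then form paths and circles, with the unmarked idle legs on their left. There are $O(E)$ paths on average. Each circle follows a face of the ribbon graph formed by the segments and the unmarked active chords, so there are $O(E)$ circles on average by Lemma 4.1(1). Cutting each circle once gives a comb.

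Put $\kappa_\top=1/2$, $\kappa_\bot=p$, and $\kappa_c=1/D$ for colors. The number $v_c$ of sites with center $c$ has mean at most $2\kappa_cm$ and variance $O(n^{3/2})$, and $|Z'_c|\le v_c/2+2\sqrt n$. By revealing and deleting $O(n^{3/4})$ chords on average, we ensure that $|Z_c'|\le\kappa_cm$ always holds.

Each $Z_c'$ is now a mixture of combs with $O(R)$ types and $O(E)$ paths on average, and $\sum_c\mathbb E|Z_c'|\ge|Y|-O(E)$. No independence between the pieces will be needed.

**Recursion.** Draw in each $Z_c'$ a ribbon graph realizing $\gamma_j(Z_c',\kappa_cm)$. On every edge of $Y$, at most $4N+1$ colors appear, and each of their combs has weight at most two. The combs $Z_\bot'$ and $Z_\top'$ have weight at most one on fixed edges and at most two on chords. So the union of the drawings has multiplicity at most $B^{j+1}$. Its load is at most
$$\theta^jm^\alpha\big(2^{-\alpha}+p^\alpha+2(4N+1)D^{-\alpha}\big)=\theta^{j+1}m^\alpha$$
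on fixed edges, and at most twice this on chords. Applying (1) conditionally to each $Z_c'$, we get
$$\mathbb E[2\gamma_{j+1}(Y,m)]\ge|Y|-O\big((A_0^{j+1}+B^{j+1})E\big),$$
where the implied constant depends on neither $j$ nor $A_0$. This proves (1) for $j+1$, provided $A_0$ is large enough. ∎

## 5 The Planted Matching Is Almost Uniform

For two triples $V$ and $V'$, write $\mathbf V=(V,V')$ and $\mathbf X^i=(X^i,X'^i)$, where $i\in\{-,0,+\}$. Proposition 4.2 rests on an inequality about a single site.

**Lemma 5.1.** *If $L$ is large enough, then every coupling of two copies $V,V'$ of the triple of Section 4.2 satisfies*
$$\sum_{i\in\{-,0,+\}}I(X^i;X'^i)\le2\,I(V;V').$$

### 5.1 Proof of Proposition 4.2

Put $\Phi(V)=H(V)-\frac12\sum_iH(X^i)$, and define $\Phi(\mathbf V)$ in the same way. Lemma 5.1 says that $\Phi(\mathbf V)\le2\Phi(V)$ for every coupling.

Let $m$ be the number of chords, $\Omega$ the set of matchings of the comb, and $\pi$ the planted matching. Let $\Delta=Rn^{7/8}\log n$. By Theorem 2.3, it suffices to prove that $H(\pi)\ge\log|\Omega|-O(\Delta)$.

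We use the following count. Suppose that the sites carry labels from a fixed alphabet with an involution, and let $\nu_t$ be the empirical law of the labels in type $t$. If some matching is compatible with the labels, then by Stirling's formula the logarithm of the number of compatible matchings is
$$\log|\Omega|-\tfrac12\sum_tn_tH(\nu_t)+O(R\log n).\tag{2}$$

**One copy.** The Markov property gives $H(\Xi)=2m\,(H(V)-H(X^-))+b_1H(X^-)$. By concavity, $\mathbb E\sum_tn_tH(\nu_t)$ is at most $2m$ times the entropy of the label of a random site. Since $O(Rn^{3/4})$ sites are marked on average, this is at most $2mH(X^0)+O(\Delta)$. Thus (2) gives
$$H(\pi,\Xi)\ge\log|\Omega|+2m\Phi(V)+b_1H(X^-)-O(\Delta).\tag{3}$$

**Two copies.** Given $\pi$, let $\Xi'$ be an independent sample from the conditional law of $\Xi$. Then $\Xi'$ has the same law as $\Xi$, and
$$H(\pi)=2H(\pi,\Xi)-H(\pi,\Xi,\Xi').\tag{4}$$
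Each site now has a pair of labels. Let $\Theta$ be the list of the empirical laws of these pairs in all the types. It is a function of $(\Xi,\Xi')$, and $H(\Theta)=O(R\log n)$.

Apply the chain rule along each segment in both directions, and take the average. Since $H(\mathbf X_x^\pm\mid\Theta)\le2H(X^-)$ at the ends of the segments, we obtain
$$H(\Xi,\Xi'\mid\Theta)\le\sum_x\Big(H(\mathbf V_x\mid\Theta)-\tfrac12H(\mathbf X_x^-\mid\Theta)-\tfrac12H(\mathbf X_x^+\mid\Theta)\Big)+2b_1H(X^-).$$

The matching $\pi$ is compatible with the pairs of labels. Given $\Theta$, the empirical law in type $t$ is the average of the conditional laws at the sites of that type. Hence (2), concavity, and the bound on the number of marked sites give
$$H(\pi\mid\Xi,\Xi')\le\log|\Omega|-\tfrac12\sum_xH(\mathbf X_x^0\mid\Theta)+O(\Delta).$$
Adding these two estimates, and writing $\Phi(\cdot\mid\Theta)$ for $\Phi$ with conditional entropies,
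$$H(\pi,\Xi,\Xi')\le\log|\Omega|+\sum_x\Phi(\mathbf V_x\mid\Theta)+2b_1H(X^-)+O(\Delta).\tag{5}$$

Given $\Theta$, the law of $\mathbf V_x$ is only approximately a coupling of two copies of $V$. Let $\iota_x=I(V_x;\Theta)+I(V_x';\Theta)$. A joint law whose marginals are at total variation distances $\tau$ and $\tau'$ from the law of $V$ is at distance at most $\tau+\tau'$ from a coupling. So Lemma 5.1 and Pinsker's inequality give
$$\Phi(\mathbf V_x\mid\Theta)\le2\Phi(V)+O(\iota_x^{1/4}).$$

The sites can be partitioned into $\lceil\sqrt n\rceil$ sets, each meeting every segment at most once. Within each set the $V_x$ are independent, and so are the $V'_x$. Therefore $\sum_x\iota_x\le2\lceil\sqrt n\rceil H(\Theta)$, and Hölder's inequality gives $\sum_x\iota_x^{1/4}=O(\Delta)$. The sum in (5) is thus at most $4m\Phi(V)+O(\Delta)$. Substituting (3) and (5) in (4) yields $H(\pi)\ge\log|\Omega|-O(\Delta)$. ∎

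### 5.2 Proof of Lemma 5.1

In this subsection $p$ and $\beta$ are fixed and $L\to\infty$. We write $f_i$ for a function of $\mathbf X^i$. When $V$ and $V'$ are independent, we say that $f_i$ is **$\Lambda$-tame** if
$$\|f_i\|\le1,\qquad\mathbb E[f_i^2\mid X^i]\le\Lambda,\qquad\mathbb E[f_i^2\mid X'^i]\le\Lambda.$$
The condition $\beta<3$ is used in part (b) of the next lemma.

**Lemma 5.2.** *Let $V$ and $V'$ be independent active triples. Uniformly over the functions $f_-,f_0,f_+$:*

- *(a) $\mathbb E|f_-f_0f_+|\le2D\,\|f_-\|\|f_0\|\|f_+\|$;*
- *(b) if all three functions are $L^{25}$-tame, then $\mathbb E|f_-f_0f_+|\le1+o(1)$;*
- *(c) $\operatorname{Var}(f_-+f_0+f_+)\le(2+o(1))\sum_i\operatorname{Var}f_i$.*

*Proof.* We may assume that all letters are independent uniform colors, rather than distinct ones. Indeed, since $N^2=o(D)$, the true law of $V$ is at most $1+o(1)$ times this modified law. Moreover, each possible value of $X^i$ is at least as likely under the true law as under the modified one. So extending $f_i$ by zero increases neither its norm nor its conditional norms. For (c), we center each $f_i$ before extending it.

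Let $\mathbf z=(z,z')$. Given $\mathbf z$ and the four coins, the six words $W_j,W_j'$ are independent, and each is used by at most two of the functions. After these words are integrated out of the $f_i^2$, each coin is also used by at most two of the resulting functions. Applying Theorem 2.2 twice,
$$\mathbb E\big[|f_-f_0f_+|\ \big|\ \mathbf z\big]\le\prod_iv_i(\mathbf z)^{1/2},\qquad\text{where }v_i(\mathbf z)=\mathbb E[f_i^2\mid\mathbf z].\tag{6}$$
Since $v_0\le D^2\|f_0\|^2$, part (a) follows from the Cauchy–Schwarz inequality.

Next we show that a single word says little about $z$. For a function $h$ on colors, put $Qh=\mathbb E[h(z)\mid X^i]$. If $X^i$ contains no color, then $Qh=\mathbb Eh$. Otherwise, given that $X^i$ has $k+1$ colors $c_0,\dots,c_k$, these are independent and uniform, and
$$Qh=\sum_j\omega_j\,h(c_j),$$
where $\omega_j$, the probability that $z$ is in position $j$, depends only on $j$ and $k$.

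With probability $1-L^{-\omega(1)}$ we have $L\le k\le4N-L$. In that case the weights are supported on an interval of at least $L$ positions, in which consecutive weights differ by a factor at most $e^{2/L}$. Hence $\omega_j\le e^2/L$ for all $j$.

For (c), apply (6) to the functions $1+t(f_i-\mathbb E[f_i\mid\mathbf z])$ and let $t\to0$. The terms of order $t^2$ give $\operatorname{Var}(\sum_if_i\mid\mathbf z)\le2\sum_i\operatorname{Var}(f_i\mid\mathbf z)$. If $\mathbb Eh=0$, then $\|Qh\|^2\le\mathbb E[\sum_j\omega_j^2]\,\|h\|^2=o(1)\|h\|^2$. So $Q\otimes Q$ and its adjoint have norm $o(1)$ on functions of mean zero. This means that $\operatorname{Var}\mathbb E[f_i\mid\mathbf z]=o(1)\operatorname{Var}f_i$, and (c) follows from the law of total variance.

For (b), by (6) and Hölder's inequality, it suffices to prove that $\|v_i\|_{3/2}\le1+o(1)$. Equivalently, we must show that
$$\mathbb E[v_i\psi]=\mathbb E\big[f_i^2\cdot(Q\otimes Q)\psi\big]\le1+o(1)$$
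for every function $\psi(z,z')\ge0$ with $\|\psi\|_3=1$.

A function $h\ge0$ on colors satisfies $\mathbb Eh\le\|h\|_3$ and $h\le D^{1/3}\|h\|_3$. Since $D^{1/3}/L\le L^{\beta/3-1}$ and $\beta<3$, Chernoff's bound gives
$$\Pr\big[Qh>(1+\zeta)\|h\|_3\big]=L^{-\omega(1)},\qquad\text{where }\zeta=1/\log L,$$
uniformly in $h$. Apply this to $X^i$ with each of the $D$ functions $\psi(\cdot,z')$. Apply it also to $X'^i$ with the function $z'\mapsto\|\psi(\cdot,z')\|_3$, whose $L^3$ norm is one.

We find that $(Q\otimes Q)\psi\le(1+\zeta)^2$, unless $X^i$ or $X'^i$ lies in an exceptional set of probability $L^{-\omega(1)}$. Since $\psi\le D^{2/3}$ and $f_i$ is tame, the exceptional sets contribute at most $2D^{2/3}L^{25}L^{-\omega(1)}=o(1)$. ∎

For independent active triples, put $f_-*f_+=\mathbb E[f_-f_+\mid\mathbf X^0]$. Part (a) says that $\|f_-*f_+\|\le2D\|f_-\|\|f_+\|$. Moreover,
$$\|f_-*f_+\|\le1+o(1)\quad\text{if $f_-$ and $f_+$ are $L^9$-tame.}\tag{7}$$
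To see this, fix $V$ and apply (a) to functions of $V'$ alone. Averaging over $V$ given $X^0$ yields $\mathbb E[(f_-*f_+)^2\mid X^0]\le(2DL^9)^2\le L^{25}$, and the same holds given $X'^0$. So if $\|f_-*f_+\|>1$, then $f_0=(f_-*f_+)/\|f_-*f_+\|$ is $L^{25}$-tame, and (b) applies.

The estimates so far have an error $o(1)$. The idle triples will absorb it.

*Proof of Lemma 5.1.* Fix a coupling. Let $F_i\ge0$ be the square root of the density of the law of $\mathbf X^i$ under this coupling, with respect to its law under the independent coupling. From now on, all expectations refer to the independent coupling. Then
$$\mathbb E[F_i^2\mid X^i]=\mathbb E[F_i^2\mid X'^i]=1.\tag{8}$$
By Jensen's inequality,
$$\tfrac12\sum_iI(X^i;X'^i)\le I(V;V')+\log\mathbb E[F_-F_0F_+].$$
Since $\|F_0\|=1$, it suffices to prove that $\mathbb E\big[\mathbb E[F_-F_+\mid\mathbf X^0]^2\big]\le1$.

The pair $\mathbf X^0$ determines which triples are active, so this quantity is the average of its conditional values in four cases. The law of $\mathbf X^-$ and of $\mathbf X^+$ is the same in each case. Write $F_\pm=m_\pm+u_\pm$, where $m_\pm=\mathbb EF_\pm$, and put $\delta=\max(\|u_-\|,\|u_+\|)$. We show that the four values are at most
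$$1,\qquad1-\tfrac p8\delta^2,\qquad1-\tfrac p8\delta^2,\qquad1+\tfrac p8\delta^2 ,$$
which proves the lemma.

**Both triples idle.** The bound is the Cauchy–Schwarz inequality.

**One triple active.** Say that $V$ is active and $V'$ is idle. Put $J=\langle F_-(X^-,\cdot),F_+(X^+,\cdot)\rangle$. By (8), this is an inner product of unit vectors, so $0\le J\le1$, and the value in this case is at most $\mathbb EJ$.

The word $X^+$ is empty with probability $p$, independently of $X^-$. With $h(x,x')=F_+(\emptyset,x')$, we get
$$1-\mathbb EJ=\tfrac12\,\mathbb E\|F_-(X^-,\cdot)-F_+(X^+,\cdot)\|^2\ge\tfrac p2\|F_--h\|^2 .$$
For each $x'$, the function $F_-(\cdot,x')$ has norm one and $h(\cdot,x')$ is a non-negative constant. Hence $\|h-1\|\le\|F_--h\|$, and so $\|u_-\|\le\|F_--1\|\le2\|F_--h\|$. Thus $1-\mathbb EJ\ge\frac p8\|u_-\|^2$. The same argument applies to $u_+$, so $\mathbb EJ\le1-\frac p8\delta^2$.

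**Both triples active.** We must bound $\|F_-*F_+\|^2$. If $\delta\ge p/200$, then (7) and (8) give the bound $1+o(1)\le1+\frac p8\delta^2$. So assume that $\delta<p/200$.

If $\delta\ge L^{-4}$, the functions $u_\pm/\delta$ are $L^9$-tame by (8), and we use (7). Otherwise we use (a). In both cases,
$$\|u_-*u_+\|\le2\delta\max(\delta,1/L).$$

Put $y=m_+u_-+m_-u_+$, $y_0=\mathbb E[y\mid\mathbf X^0]$, and $a=m_+^2\|u_-\|^2+m_-^2\|u_+\|^2$. We have $\|y_0\|\le2\delta$ and $\|y+y_0\|^2=\|y\|^2+3\|y_0\|^2$. Therefore (c), applied to $m_+u_-$, $y_0$, and $m_-u_+$, gives
$$2m_-m_+\mathbb E[u_-u_+]+\|y_0\|^2\le a+o(1)\,\delta^2 .$$
Also $m_-^2m_+^2+a\le(m_-^2+\|u_-\|^2)(m_+^2+\|u_+\|^2)=1$. Since $F_-*F_+=m_-m_++y_0+u_-*u_+$, we conclude that
$$\begin{aligned}\|F_-*F_+\|^2&=m_-^2m_+^2+2m_-m_+\mathbb E[u_-u_+]+\|y_0\|^2+2\langle y_0,u_-*u_+\rangle+\|u_-*u_+\|^2\\&\le1+\big(o(1)+12\max(\delta,1/L)\big)\delta^2\ \le\ 1+\tfrac p8\delta^2\end{aligned}$$
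for $L$ large enough. ∎

This completes the proof of Theorem 3.1.

## 6 A Matching Lower Bound

We now show that no combinatorial map has a better exponent than $M_g$. A one-vertex triangulation of genus $g$ has $n=4g-2$ triangles, and its dual graph is trivalent with one face.

**Theorem 6.1.** *There is a constant $c>0$ such that, for every large $g$ and every combinatorial map $M$ of a cellular graph of genus $g$, the proportion of one-vertex triangulations of genus $g$ on which $M$ has an embedding of length at most $c\,g^{4/3}/\log^3g$ is at most $2^{-g}$.*

The proof in [10] describes a surface by about $12g$ large integers. We contract both graphs so that about $6g$ suffice.

*Proof.* As in Section 2.2, we may assume that $M$ is trivalent with one face. Let $g\le\Lambda\le g^2$. We count the trivalent one-face graphs $G^*$ that can be embedded with at most $\Lambda$ crossings with $M$.

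Let $k=\lceil\log g\rceil$. In each of the two graphs, partition a spanning tree into subtrees with between $k$ and $3k$ vertices. For $M$, this choice is made once and for all. Contract each subtree, by pulling the incident edges along it to one of its vertices. Each original edge then carries $O(k)$ strands. We obtain one-face graphs $M'$ and $G'$, with $O(g/k)$ vertices each, that cross $O(k^2\Lambda)$ times. Given $G'$, there are $2^{O(g)}$ possibilities for $G^*$, since it suffices to choose a plane tree at each vertex.

The graph $M'$ has $e=2g+O(g/k)$ edges and cuts the surface into a polygon with $2e$ sides. Triangulate this polygon in $O(\log g)$ rounds, each of which cuts off disjoint ears and roughly halves the number of sides. Draw every diagonal close to the two sides that it replaces. The resulting triangulation has $e'=3e-3=6g+O(g/k)$ edges, which cross $G'$ at most $\Lambda'=O(\Lambda\log^3g)$ times in total. All the vertices of $G'$ lie in the last triangle.

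Join these vertices to one corner of that triangle by disjoint arcs, following a spanning tree of the graph dual to the overlay. Complete to a triangulation $T$ in a fixed way, with diagonals drawn along these arcs and the sides. This adds $O(g/k)$ edges, each crossing $G'$ at most $g^{O(1)}$ times. The combinatorial type of $T$ depends only on $M$ and on the number of vertices of $G'$.

The edges of $G'$ are disjoint arcs between vertices of $T$. They are essential and pairwise non-isotopic, because $G'$ has one face. Such a system of arcs is determined up to isotopy by the set of edges of $T$ that it contains and by its minimal intersection numbers with the edges of $T$. Indeed, in minimal position, three intersection numbers determine the picture inside a triangle (see [16]). So the number of possibilities for $G^*$ is at most
$$2^{O(g)}\,g^{O(g/k)}\binom{\Lambda'+e'}{e'}\le2^{O(g)}\left(\frac{\Lambda\log^3g}{g}\right)^{6g}.$$

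On the other hand, there are $\frac{2(6g-3)!}{12^g\,g!\,(3g-2)!}$ rooted trivalent one-face maps of genus $g$ [19], and hence at least $2^{-O(g)}g^{2g}$ one-vertex triangulations. The proportion in question is therefore at most $(C\Lambda\log^3g/g^{4/3})^{6g}$ for an absolute constant $C$, and the theorem follows. ∎

The exponent is thus $4/3$ for cut graphs with a prescribed map. For pants decompositions, whose combinatorial type is not prescribed, a gap remains between $7/6$ and $4/3$. It would also be interesting to know whether the embedding of Corollary 3.2 can be computed in polynomial time.
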